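\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{oss}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tn}{\tilde\nu}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\textbf{Schoen--Simon theory for one-sided stable minimal immersions via harmonic spinors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the two-sidedness hypothesis from the sheeting theorem for smooth stable minimal immersions of bounded area, in every dimension $n$. We also prove sheeting near classical cones and near unions of hyperplanes. It follows that a sequence of stable minimal immersions with bounded area, one-sided or not, subconverges smoothly away from a closed set of dimension at most $n-5$.

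Neither the tilt function nor the length of the second fundamental form is an admissible test function on a one-sided hypersurface. We use instead the fact that stability is equivalent to a coercivity inequality for a Dirac operator.
\end{abstract}

\section{Introduction}

\noindent\textbf{Part I: the sheeting theorem}. A minimal hypersurface $M$ immersed in an open subset of $\R^{n+1}$ is \emph{stable} if the second variation of area is non-negative for all compactly supported variations of the immersion. If $\nu$ is a local unit normal and $A$ is the second fundamental form, this means
\begin{equation}\label{stab}
Q(\phi):=\int_M|\nabla\phi|^2-|A|^2|\phi|^2\ \geq 0
\end{equation}
for all compactly supported $\phi$ \emph{that change sign with $\nu$}.

When $M$ is two-sided, every function can be used in \eqref{stab}. The curvature estimates of Schoen--Simon--Yau \cite{SSY}, the theory of Schoen--Simon \cite{SS}, and Bellettini's extensions of both \cite{B} depend on this freedom: they test with functions of $|A|$ or of the tilt
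\[g=\sqrt{1-(\nu\cdot e_{n+1})^2}.\]
Two-sidedness is also assumed in the later compactness theorems for immersions \cite{HLW,MX,WZ} and in the stable Bernstein theorem, completed in \cite{HLW2}. One cannot pass to the double cover, since \eqref{stab} then covers only odd functions. For $n=2$, Ros \cite{Ros} showed that complete one-sided stable minimal surfaces do not exist. The higher-dimensional problem is among the open questions in \cite{C}.

We prove that the central result of the theory, \cite[Theorem 6]{B}, holds without two-sidedness under an area bound. Throughout, a \emph{stable hypersurface} is a smooth, properly immersed minimal hypersurface satisfying \eqref{stab}. It may be one-sided or disconnected.

\begin{thm}[sheeting near a hyperplane]\label{T1}
Let $n\geq2$ and $\Lambda>0$. There exist $\eps,C>0$, depending only on $n$ and $\Lambda$, such that if $M$ is a stable hypersurface in $B^{n+1}_2(0)$ with area at most $\Lambda$ and $\int_Mg^2\leq\eps$, then
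\[\sup_{M\cap B^{n+1}_1(0)}(g+|A|)\leq C\Big(\int_Mg^2\Big)^{1/2}.\]
\end{thm}

In particular, a stable hypersurface weakly close to a hyperplane of any multiplicity is, in the interior, a union of smooth graphs.

The proof starts from the identity $Q(\nu\chi)=2\|D\chi\|_2^2-\|\nabla\chi\|_2^2$, where $D$ is the hypersurface Dirac operator, which needs no orientation. The upward unit normal solves the Dirac equation except along the folds of $M$. It is therefore close to a harmonic spinor, with an error governed by the \emph{area} of the set where $M$ is steep, and not by its capacity. This gives a mean value inequality for $g^2$ with an error term. After a blow-up, we show that the steep set carries a negligible fraction of the tilt-excess. The mean value inequality then forces that set to be empty.

\medskip

\noindent\textbf{Part II: compactness}. A \emph{classical cone} is a stationary sum of half-hyperplanes with a common boundary.

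\begin{thm}[sheeting near cones]\label{T2}
Let $n\geq 2$ and let $M_j$ be stable hypersurfaces in $B^{n+1}_2(0)$ that converge as varifolds to $\mathbf C$, a classical cone or a finite sum of hyperplanes through $0$. Then $|A_{M_j}|\to0$ locally uniformly. In particular, $\mathbf C$ is a sum of hyperplanes.
\end{thm}

\begin{thm}[regularity and compactness]\label{T3}
Let $n\geq2$ and let $M_j$ be stable hypersurfaces in an open set $U\subset\R^{n+1}$, with locally uniformly bounded area. There is a relatively closed set $\Sigma\subset U$ with $\dim_{\mathcal H}\Sigma\leq n-5$ (empty if $n\leq4$) such that a subsequence converges as varifolds in $U$, and smoothly as immersions in $U\setminus\Sigma$, to a stable hypersurface in $U\setminus\Sigma$.
\end{thm}

\begin{cor}[Bernstein-type theorem]\label{Cor}
Let $M$ be a stable hypersurface in $\R^{n+1}$ with Euclidean area growth. Suppose that one tangent cone at infinity is a sum of hyperplanes, or is invariant under translations along an $(n-4)$-dimensional subspace. Then $M$ is a union of hyperplanes.
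\end{cor}

\begin{oss}
We do not reach the bound $n-7$ of the two-sided theory. The only missing step is the exclusion of stable cones over closed one-sided minimal hypersurfaces of $S^5$ and $S^6$. Unlike \cite{B,MX,WZ}, we do not allow an a priori singular set, and our constants are not explicit.
\end{oss}

\begin{oss}
The operator $D$ goes back to Witten \cite{W}. Spinors were used on two-sided stable hypersurfaces in \cite{BP,St}. Section \ref{S:lip} adapts the Lipschitz approximation of Almgren \cite{Alm} and Menne \cite{Me}. The averaging over truncation levels in Section \ref{S:mv} is Lewis's \cite{L}. Section \ref{S:slab} combines Derrick's scaling argument \cite{De} with an idea of Alberti--Marchese \cite{AM}. The test function for four-dimensional cones is Savo's \cite{Sa}.
\end{oss}

\part{The sheeting theorem}

We assume $n\geq3$; the case $n=2$ follows by taking a product with $\R$. We identify $M$ with the domain of the immersion. We write $e=e_{n+1}$, $h=x_{n+1}$, $\pi$ for the projection onto $\R^n$, and $C_r(y)=B_r(y)\times\R$. The unit normal with $\tn\cdot e\geq0$ is denoted by $\tn$; it may be discontinuous.

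A \emph{piece} is a set $P\subset M$ of locally finite perimeter. Its perimeter measure, pushed forward to $\R^{n+1}$, is $\sigma_P$, and it bounds the first variation of the varifold $|P|$. Constants, including those implied by $\ls$, depend on $n$ and on a fixed bound $q_0$ for the multiplicities. We freely use monotonicity, Allard's compactness theorem and the Michael--Simon inequality; see \cite{Si}.

\section{Stability and harmonic spinors}

Let $Cl$ be the Clifford algebra of $\R^{n+1}$, with $v^2=-|v|^2$ and its standard inner product. Left multiplication by a unit vector is skew-symmetric and orthogonal. For $\chi:M\to Cl$ and a tangent orthonormal frame $\tau_i$, set $D\chi=\sum_i\tau_i\,\partial_i\chi$. This operator is elliptic, and it is symmetric because $M$ is minimal. We call $\psi$ \emph{harmonic} if $D\psi=0$. In that case
\begin{equation}\label{CR}
\sum_{j\neq i}\tau_i\tau_j\,\partial_j\psi=\partial_i\psi\qquad\text{for each }i.
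\end{equation}

\begin{lem}\label{L:id}
For compactly supported $\chi$ we have $Q(\nu\chi)=2\|D\chi\|_2^2-\|\nabla\chi\|_2^2$. Hence $\|\nabla\chi\|_2^2\leq2\|D\chi\|_2^2$ on a stable hypersurface.
\end{lem}

\begin{proof}
At a point where the frame is parallel, $\partial_i\tau_j=A_{ij}\nu$ and $\partial_j\nu=-\sum_iA_{ij}\tau_i$. Thus $D^2\chi=-\Delta\chi+\sum_j\nu(\partial_j\nu)\partial_j\chi$, and
\[\|D\chi\|_2^2=\|\nabla\chi\|_2^2+I,\qquad I=\int\sum_j\ip{\nu(\partial_j\nu)\partial_j\chi}{\chi}.\]
Expanding $|\nabla(\nu\chi)|^2$ gives $Q(\nu\chi)=\|\nabla\chi\|_2^2+2I$. Each component of $\nu\chi$ is admissible in \eqref{stab}.
\end{proof}

\begin{lem}\label{L:harm}
Let $M$ be stable in $U$, and let $F\in L^2(M;Cl)$ satisfy $|\int\ip F{D\chi}|\leq a\|\nabla\chi\|_2$ for all compactly supported $\chi$. Then there is a harmonic $\psi$ with $\|F-\psi\|_2\leq\sqrt2a$. On $U'\Subset U$ it satisfies
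\[\|\nabla\psi\|_{L^2(U')}+\|\psi\|_{L^{2n/(n-2)}(U')}\leq C(U',U)\|\psi\|_{L^2(U)}.\]
If $P$ is a piece and $c\in Cl$, the hypothesis holds for $F=c1_P$ with $a\ls|c|\,\sigma_P(U)^{n/(2n-2)}$.
\end{lem}

\begin{proof}
Subtract from $F$ its projection onto the closure of $\{D\chi\}$. By Lemma \ref{L:id} this projection has norm at most $\sqrt2a$. The interior estimate follows from Lemma \ref{L:id}, applied to $\psi$ times a cut-off function, and the Michael--Simon inequality.

For the last claim, let $\|\nabla\chi\|_2=1$ and truncate $\chi$ at level $L$. The divergence theorem bounds the contribution of the truncation to $\int_PD\chi$ by $CL\sigma_P(U)$. The remainder contributes at most $C|\{|\chi|>L\}|^{1/2}\ls L^{-n/(n-2)}$. Now optimise in $L$.
\end{proof}

\section{Lipschitz truncation}\label{S:lip}

In this section $W$ is either a stationary integral varifold, with $\sigma=0$, or $W=|P|$, with $\sigma=\sigma_P$. The \emph{mass ratio} of $B_r(y)\subset\R^n$ is $\|W\|(C_r(y))/\omega_nr^n$.

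\begin{lem}\label{L:int}
Let $W_j$ be integral varifolds in $C_1$ with bounded mass and $\int g^2dW_j+\|\delta W_j\|(C_1)\to0$. Then $\pi_\#\|W_j\|$ subconverges to an integer multiple of Lebesgue measure.
\end{lem}

\begin{proof}
Apply Allard's theorem to the sum of the vertical integer translates of $W_j$. The limit is stationary, integral and has $g=0$, so it is a sum of horizontal discs.
\end{proof}

Call $B_r(y)$ \emph{bad} if
\[\|W\|(C_r(y)\cap\{g\geq\delta\})>\delta r^n\quad\text{or}\quad\sigma(C_r(y))>\delta r^{n-1}.\]
By Lemma \ref{L:int}, every small $\delta$ has the following property, even with the two right-hand sides doubled. If $B_r(y)$ is not bad and has mass ratio at most $q_0+1$, then the mass ratios of all balls in $B_{r/2}(y)$ of radius at least $r/10$ are within $1/4$ of a single integer. This integer therefore propagates to smaller scales until a bad ball is met. We fix such a $\delta$.

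We say that $W$ is \emph{$(q,\eps)$-flat}, where $q\le q_0$, if $h$ is bounded on $\spt\|W\|\cap C_{10}$, all balls in $B_{10}$ of radius at least $1/2$ have mass ratio within $1/4$ of $q$, and
\[\bE+\sigma(C_{10})\leq\eps,\qquad\text{where }\bE=\int_{C_{10}}g^2\,dW.\]
We say \emph{flat} when $\eps$ is a sufficiently small constant. Flatness \emph{at scale $r$ about $y$} is defined by rescaling.

For flat $W$, let $Z$ be the union of the bad balls with centre in $B_9$ and radius at most $1$, and put $m=|Z|$. Vitali's lemma, applied to maximal bad balls, gives
\begin{equation}\label{Z}
\|W\|(C_8\cap\pi^{-1}Z)\ls m\ls\|W\|(C_{10}\cap\{g\geq\delta\})+\sigma(C_{10})^{n/(n-1)}.
\end{equation}

\begin{lem}\label{L:lip}
Let $W$ be flat with multiplicity $q$. Let $\chi:M\to Cl$ be smooth if $W=|P|$, and let $\chi=0$ otherwise. For $\lambda>C\|\nabla\chi\|_{L^2(P)}$ set
\[Z_\lambda=B_8\cap\Big(Z\cup\Big\{y:\int_{P\cap C_r(y)}|\nabla\chi|>\lambda r^n\text{ for some }r\leq1\Big\}\Big).\]
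Then $|Z_\lambda|+\|W\|(\pi^{-1}Z_\lambda)\ls m+\lambda^{-2}\|\nabla\chi\|_{L^2(P)}^2$. Moreover, there is a $q$-valued map $(u,\chi_\lambda)$ on $B_7$, with $\operatorname{Lip}(u,\chi_\lambda/\lambda)\ls1$, whose value at a.e.\ $y\notin Z_\lambda$ lists the values of $(h,\chi)$ on the fibre over $y$. On these fibres $g<\delta$.
\end{lem}

\begin{proof}
At points outside $Z$ all mass ratios are close to $q$. By the area formula and Lebesgue differentiation, almost every such fibre consists of $q$ points, counted with multiplicity, all with $g<\delta$. The measure bounds follow from \eqref{Z}, the Cauchy--Schwarz inequality and Vitali's lemma.

Let $y,y'\notin Z_\lambda$ be two such points, with $d=|y-y'|\leq1/8$. For a $1$-Lipschitz function $\varphi$, let $W_t$ be the restriction of $W$ to $\{\varphi(h,\chi/\lambda)>t\}$. Then $\|\delta W_t\|\leq\sigma+s_t$, where the coarea formula gives $\int s_t(C_r(y))\,dt\ls r^n$, and likewise at $y'$.

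Sum over dyadic radii. Outside a set of $t$ of measure $\ls d$, we get $s_t(C_r(y)),s_t(C_r(y'))\leq\delta r^{n-1}$ for all $r\leq4d$. For these $t$, the integer associated with $W_t$ on $B_{4d}(y)$ propagates down to both $y$ and $y'$. So the two fibres contain equally many points with $\varphi>t$. Integrating in $t$, the sums of $\varphi$ over the two fibres differ by at most $Cd$.

By Kantorovich duality this is the required Lipschitz bound. It extends to larger distances by chaining, since $|Z_\lambda|$ is small. Finally, Lipschitz $q$-valued maps extend with comparable constant \cite[Theorem 1.7]{DS1}.
\end{proof}

The graph of a Lipschitz $q$-valued map is a current with no boundary over the interior of its domain \cite[Theorem 2.1]{DS2}. Orienting $P$ by $\tn$, we obtain:
\begin{itemize}
\item[(S)] If $\alpha$ is a smooth $(n-1)$-form on $\R^{n+1}\times Cl$, supported over a compact subset of $B_7$, then the integral of $d\alpha$ over the graph of $\chi$ on $P\setminus\pi^{-1}Z_\lambda$ is minus its integral over the graph of $(u,\chi_\lambda)$ on $Z_\lambda$.
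\end{itemize}
Let $\Omega$ be the volume element of $Cl$, and regard $dx$ as a $Cl$-valued form. Up to constant factors, the integrands
\begin{equation}\label{forms}
\ip\tn{D\chi}\qquad\text{and}\qquad\sum_{i\neq j}\ip{\partial_i\chi}{\tn\tau_i\tau_j\partial_j\psi}
\end{equation}
are the exact forms $\langle\Omega(dx)^{n-1}\wedge d\chi\rangle$ and $\langle d\chi\wedge\Omega(dx)^{n-2}\wedge d\psi\rangle$.

Apply (S) with $\lambda=m^{-1/2}\|\nabla\chi\|_2$, or with $\lambda\to\infty$ if $m=0$. Both $P$ and the Lipschitz graph contribute $\ls m^{1/2}\|\nabla\chi\|_2$ over $Z_\lambda$. Hence
\begin{align}
\Big|\int_P\ip\tn{D\chi}\Big|&\ls m^{1/2}\|\nabla\chi\|_2&&\text{if }\spt\chi\subset C_6,\label{fold}\\
\Big|\int_Pdf\wedge d\chi\wedge\varpi\Big|&\leq C(f,\varpi)\,m^{1/2}\|\nabla\chi\|_2&&\text{if }\spt f\subset C_6.\label{null}
\end{align}
Here $f$ is a smooth ambient function and $\varpi$ is a constant $(n-2)$-form. For \eqref{fold}, multiply the primitive by a cut-off function equal to $1$ on $B_6$, and note that $|\chi_\lambda|\ls\lambda$.

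\section{A mean value inequality for the tilt}\label{S:mv}

For a flat piece we abbreviate $\sigma=\sigma_P(C_{10})$ and set
\[\bm=m+\sigma^{n/(n-1)},\qquad\cR=(\bE+\bm)^{1-\beta}\bm^\beta+\sigma.\]

\begin{Prop}\label{P:sub}
Let $M$ be stable in $B_{10}\times(-2H,2H)$, and let $P$ be a flat piece with $|h|\leq H$. Let $\eta\geq0$ be supported over $B_2$, with $\|\eta\|_{C^2}\leq1$ and $\eta(y,t)\leq K\eta(y,t')$ for $|t|,|t'|\leq H$. Then, for $C,\beta>0$ depending also on $H$ and $K$,
\[\int_P(1-|\nu\cdot e|)\,\Delta\eta\geq-C\cR.\]
\end{Prop}

\begin{proof}
Put $X=\bE+\bm$ and $\kappa=\bm/X$. The claim is trivial unless $\kappa$ is small. If $\bm=0$, replace it by an arbitrarily small positive number. We call a term \emph{negligible} if it is $\ls X\kappa^\beta+\sigma$ for some $\beta>0$.

By \eqref{fold} and Lemma \ref{L:harm}, there is a harmonic $\psi$ over $B_6$ such that $\xi=1_P(\tn-e)-\psi$ satisfies $\|\xi\|_2^2\ls\bm$. Cut $\psi$ off outside $B_5\times[-H,H]$. Then $\|\nabla\psi\|_2^2+\|\psi\|_{2n/(n-2)}^2\ls X$.

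Apply Lemma \ref{L:lip} to $\psi$, with $|u|\leq H$ and
\[\lambda_0:=X^{1/2}\kappa^{-1/8}\leq\lambda\leq\lambda_1:=X^{1/2}\kappa^{-1/4}.\]
Then $\lambda^2|Z_\lambda|\ls X$ and $|Z_\lambda|\ls\kappa^{1/4}$. The Sobolev inequality on $B_7$ gives $\|\psi_\lambda\|_{2n/(n-2)}^2\ls X$.

Take $\chi=\eta e\psi$ in the second form of \eqref{forms}. By \eqref{CR} the integrand becomes
\[\eta\,(\tn\cdot e)|\nabla\psi|^2+\ip{e\psi}{\tn\,\partial_{\nabla\eta}\psi}.\]
By H\"older's inequality, the terms containing $\nabla\eta$ contribute $\ls X|Z_\lambda|^{1/n}$ over $Z_\lambda$, both on $P$ and on the Lipschitz graph. With $\bar\eta(y)=\sup_{|t|\leq H}\eta(y,t)$, property (S) therefore gives
\begin{equation}\label{e1}
\frac12\int_{P\setminus\pi^{-1}Z_\lambda}\eta|\nabla\psi|^2+\int_P\ip{e\psi}{\tn\,\partial_{\nabla\eta}\psi}\leq C\lambda^2\int_{Z_\lambda}\bar\eta+\text{negligible}.
\end{equation}

To identify the second integral, take $\Phi\in C_c^\infty(Cl)$ with
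\[\Phi(z)=1-\ip ze+(|z|^2-1)\big(\ip ze-\tfrac12\big)\qquad\text{for }|z|\leq2.\]
Since $\tn e\tn=e-2(\tn\cdot e)\tn$, we have $\Phi(\tn)=1-|\nu\cdot e|$ and $\nabla\Phi(\tn)=-\tn e(\tn-e)$. On $P$ it follows that
\[\nabla\Phi(e+\psi)=-\tn e\psi+O(|\xi|),\qquad\Phi(e+\psi)=1-|\nu\cdot e|+O(g|\xi|+|\xi|^2).\]
Up to negligible terms, the second integral in \eqref{e1} thus equals $\int_P\nabla\eta\cdot\nabla[\Phi(e+\psi)]$, and hence $-\int_P(1-|\nu\cdot e|)\Delta\eta$.

The radii that define $Z_\lambda\setminus Z$ satisfy $r^n\ls X/\lambda^2\leq\kappa^{1/4}$. On the corresponding cylinders, at least half of $\int|\nabla\psi|$ comes from $\{|\nabla\psi|>c\lambda\}$. Vitali's lemma and the hypothesis on $\eta$ give
\[\lambda^2\int_{Z_\lambda}\bar\eta+\lambda^2\int_{P\cap\pi^{-1}Z_\lambda}\eta\ls\lambda\int_{P\cap\{|\nabla\psi|>c\lambda\}}\eta|\nabla\psi|+\text{negligible}.\]
Writing $t=|\nabla\psi|$, we arrive at
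\[\int_P(1-|\nu\cdot e|)\Delta\eta\geq\int_P\eta\Big(\tfrac12\min(t,\lambda)^2-C\lambda t\,1_{\{t>c\lambda\}}\Big)-\text{negligible}.\]

Integrate the bracket over $[\lambda_0,\lambda_1]$ against $\lambda^{-1-s}d\lambda$, for a small fixed $s>0$. If $t\leq c\lambda_0$, the negative term vanishes. If $c\lambda_0<t\leq2^{-1/s}\lambda_1$, the positive term gives at least $c't^{2-s}/s$ and the negative one at most $C't^{2-s}$. The sum is then non-negative once $s$ is small. For larger $t$, the integral is at least $-C(s)t^2\lambda_1^{-s}$.

Dividing by the total weight, which is comparable to $\lambda_0^{-s}/s$, leaves an error $\ls X\kappa^{s/8}$.
\end{proof}

Part II will need Theorem \ref{T1} for certain limits of pieces. Let $\cC$ be the class of varifolds $V$, in open sets $U$, with the following property. In each $U'\Subset U$ there are stable $M_j$, pieces $P_j$, and functions $f_j:M_j\to[0,1]$ such that
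\[|P_j|\to V,\qquad\sigma_{P_j}(U')+\|f_j-1_{P_j}\|_2+\|\nabla f_j\|_2\to0.\]
This class contains the stable hypersurfaces, and is closed under rescalings and varifold limits. Its members are stationary and integral. Their second variation along any compactly supported ambient field $Y$ is non-negative, as one sees by varying $M_j$ along $f_jY$.

Proposition \ref{P:sub} passes to flat $V\in\cC$ with $|h|\leq H$, where now
\[\sigma=0,\qquad\bm:=\|V\|(C_{10}\cap\{g\geq\delta\}).\]
To see this, cut $P_j$ at suitable heights using the coarea formula, work at a slightly smaller scale, and use \eqref{Z}.

\begin{lem}\label{L:mv}
Let $W$ be a piece or a member of $\cC$. Suppose that $W$ is flat about $0$ at every scale $r=2^kr_0\leq r_1=2^Jr_0$, $k\geq0$, with $|h|\leq Hr$ on $C_{10r}$. Denoting the rescaled quantities by $\bE(r)$ and $\cR(r)$,
\[\bE(r_0)\leq C(H)\Big(\bE(r_1)+\sum_{k=0}^J\cR(2^kr_0)\Big).\]
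\end{lem}

\begin{proof}
We may assume $J\geq4$. On a minimal hypersurface, $G=(r_0^2+|x|^2)^{1-n/2}$ satisfies
\[\Delta G\leq-n(n-2)r_0^2(r_0^2+|x|^2)^{-1-n/2}.\]
Let $\theta_k(x)=\theta(\pi x/2^kr_0)$, where $\theta$ is a radially decreasing cut-off function from $B_1$ to $B_2$, and set $\theta_{-1}=0$. Apply Proposition \ref{P:sub} at scale $2^kr_0$ to $G(\theta_k-\theta_{k-1})$, and sum over $k$. The result follows because $\Delta(G\theta_J)\leq-cr_0^{-n}1_{C_{10r_0}}+Cr_1^{-n}1_{C_{2r_1}}$ on $W$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{Prop}\label{P:main}
For each $q$ there is $\eps_q>0$ such that every $(q,\eps_q)$-flat $V\in\cC$ satisfies $g^2\ls\bE$ almost everywhere in $C_1$.
\end{Prop}

Theorem \ref{T1} follows from this. For small $\eps$, the hypersurface $M$ is close in the interior to finitely many horizontal hyperplanes. So each point of $M\cap B_1^{n+1}$ lies in a cylinder of definite size whose top and bottom miss $M$, and Proposition \ref{P:main} bounds $g$ there. Each component in a smaller cylinder covers a ball, hence is a graph. Interior estimates for the minimal surface equation then bound $|A|$.

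We prove Proposition \ref{P:main} by induction on $q$; the case $q=0$ follows from monotonicity. Write
\[E(y,r)=r^{-n}\int_{C_{10r}(y)}g^2\,dV,\qquad\cE(R)=\int_{C_R}g^2\,dV,\qquad\mu=\pi_\#\big(\|V\|\llcorner\{g\geq\delta\}\big).\]
The constant $\eps$ will be small and fixed.

\subsection{Splitting}\label{S:split}

Let $V$ be $(q,\eps)$-flat at scale $4r$ about $y$. By monotonicity, its support in $C_{30r}(y)$ is covered by boundedly many balls of radius $r$. Suppose that $h$ oscillates by more than $Hr$ on the support in $C_{10r}(y)$, where $H=H(n,q_0)$ is large. Then an empty horizontal slab divides $V$ in $C_{30r}(y)$ into two members of $\cC$, both meeting $C_{10r}(y)$. By Lemma \ref{L:int}, both have multiplicity in $[1,q-1]$. The inductive hypothesis and a covering argument give
\begin{equation}\label{split}
\operatorname*{osc}_{\spt\|V\|\cap C_{10r}(y)}h>Hr\quad\Longrightarrow\quad g^2\leq CE(y,4r)<\delta^2\ \text{ in }C_{10r}(y).
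\end{equation}

Consequently, \emph{Lemma \ref{L:mv} holds for $V$ without the hypothesis on $h$}. Indeed, apply it above the largest scale at which the oscillation is too big, and then use \eqref{split}.

\subsection{The steep set is small}

Let $V$ be $(q,\eps)$-flat at all scales in $[1,4]$ about every point of $B_{3R}$, with $R$ large. Let $Z$ be the union of the bad balls of radius at most $1$. The proof of Lemma \ref{L:lip} gives Lipschitz functions $u_1\leq\dots\leq u_q$ on $\R^n$ whose graphs coincide with $V$ over $B_{3R}\setminus Z$. Let $\bar u$ be their mean, and set
\[w=(1-\Delta)^{-1}\bar u,\qquad\tau^2=\sum_i(u_i-w)^2+|\nabla w|^2,\qquad b^2=\sum_i|\nabla u_i-\nabla w|^2+|\nabla^2w|^2.\]
Then $|\bar u-w|\ls1$ and $|\nabla\tau|\leq b\ls1$. On $B_{5R/2}$ we have $|\nabla w|\leq\eps'$, where $\eps'$ is as small as we wish if $\eps$ is small and $R$ is large. By \eqref{split}, $\tau\ls1$ and $|h-w|\ls1$ over $Z$ and over $\spt\mu$.

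For a Lipschitz function $\omega\geq0$ supported in $B_{2R}$, put $\omega^\sharp(y)=\sup_{B_{10}(y)}|\nabla\omega|$. We claim that
\begin{equation}\label{cacc}
\int\omega b^2\,dy+\int\omega\,d\mu\ls\int|\nabla\omega|\,\tau b\,dy+\int\omega^\sharp\,d\mu.
\end{equation}

As in \eqref{Z}, the integrals of $\omega$ over $Z$ and over $\pi^{-1}Z$ are $\ls\int(\omega+\omega^\sharp)d\mu$. Stationarity gives $\int\nabla h\cdot\nabla(\omega(h-w))\,dV=0$. The part of this integral over $Z$ is at least
\[\delta^2\int\omega\,d\mu-C\int(\eps'\omega+\omega^\sharp)\,d\mu.\]
The rest equals $\sum_i\int_{\R^n\setminus Z}\mathbf a(\nabla u_i)\cdot\nabla(\omega(u_i-w))$, where $\mathbf a(p)=p/\sqrt{1+|p|^2}$.

Write $\mathbf a(\nabla u_i)=[\mathbf a(\nabla u_i)-\mathbf a(\nabla w)]+\mathbf a(\nabla w)$. By strict monotonicity of $\mathbf a$, the bracket contributes at least
\[c\int_{\R^n\setminus Z}\omega\sum_i|\nabla u_i-\nabla w|^2-C\int|\nabla\omega|\tau b.\]
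The contribution of $\mathbf a(\nabla w)$ can be extended to $\R^n$ at a cost $\ls\int(\eps'\omega+\omega^\sharp)d\mu$. Since $\bar u-w=-\Delta w$, it then equals
\[q\int\omega\,\Delta w\,\operatorname{div}\mathbf a(\nabla w)\geq\frac12\int\omega|\nabla^2w|^2-C\int|\nabla\omega||\nabla w||\nabla^2w|.\]
Adding these estimates proves \eqref{cacc}.

\begin{lem}\label{L:power}
In this setting, $\mu(B_R)\ls R^{n-\alpha}$ for some $\alpha=\alpha(n,q_0)>0$.
\end{lem}

\begin{proof}
We may assume $\mu(B_R)>0$, so that $\tau\ls R$ on $B_{2R}$. Take $\omega=\eta^2(1+\tau)^{-\alpha}$, where $\eta$ is a cut-off function from $B_R$ to $B_{2R}$. Then $\omega^\sharp\ls\alpha\omega+R^{-1}$. For small $\alpha$ we can absorb terms in \eqref{cacc}, obtaining
\[\mu(B_R)\ls R^{-2}\int_{B_{2R}}(1+\tau)^{2-\alpha}+R^{n-1}\ls R^{n-\alpha}.\qedhere\]
\end{proof}

Let $\cV$ consist of the $V\in\cC$ in $\R^{n+1}$ that are $(q,\eps)$-flat at all scales $r\geq1$ about all points, with $g\not\equiv0$ and $E(0,r)=O(r^{-\gamma})$ for some $\gamma>0$. We will show that $\cV$ is empty.

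For $V\in\cV$ the functions above are defined globally. Set
\[\bar\tau=(e^{-|\cdot|}*\tau^2)^{1/2},\qquad\bar b=(e^{-|\cdot|}*b^2)^{1/2}.\]
Both vary by bounded factors on balls of bounded radius. Also $|\nabla\bar\tau|\leq\min(\bar\tau,\bar b)$, and $\bar\tau\ls1$ on $\spt\mu$.

\begin{lem}\label{L:thin}
If $V\in\cV$, then
\[\lim_{s\to0}\limsup_{R\to\infty}\frac{\mu(B_R\cap\{\bar\tau\leq s\})}{\cE(4R)}=0.\]
If moreover $h$ is unbounded on $\spt\|V\|$, then
\begin{equation}\label{goal}
\mu(B_R)=o(\cE(4R))\qquad\text{as }R\to\infty.
\end{equation}
\end{lem}

\begin{proof}
All the kernels decay exponentially, and $\cE(4R)$ is bounded below. Hence $\int_{B_{3R}}(\bar b^2+|\nabla w|^2)\ls\cE(4R)$ for large $R$. Let $L=L(R)$ be the larger of $(R^{2-n}\cE(4R))^{1/2}$ and half the mean of $\bar\tau$ on $B_{3R}$. By the Poincar\'e inequality,
\[L^2|B_{3R}\cap\{\bar\tau\leq L\}|\ls R^2\cE(4R),\qquad\int_{B_{3R}}\bar\tau^2\ls R^nL^2.\]

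Use \eqref{cacc} with $\omega=\eta f$, where $f=\log_+(L/(\bar\tau+s))$ and $\eta$ is as before. We have $|\nabla f|\leq\min(1,\bar b/\bar\tau)$ and $f\bar\tau\leq L1_{\{\bar\tau\leq L\}}$. Since $L=O(R)$, also $\omega^\sharp\ls1$ for large $R$. By the Cauchy--Schwarz inequality on unit cubes, the right-hand side of \eqref{cacc} is
\[\ls\int_{B_{3R}}\big(\bar b^2+R^{-2}f^2\bar\tau^2\big)+\mu(B_{3R})\ls\cE(4R).\]
Thus, for each $s>0$ and all large $R$,
\[\mu(B_R\cap\{\bar\tau\leq s\})\,\log_+(L/2s)\ls\cE(4R).\]

Let $t$ be the mean of $w$ on $B_{2R}$. The bounds above give $\int_{C_R}(h-t)^2dV\ls R^nL^2$. Since $(h-t)^2$ is subharmonic on $V$, the oscillation of $h$ on $\spt\|V\|\cap B^{n+1}_{R/2}$ is $\ls L$. Therefore $\liminf L>0$, and $L\to\infty$ if $h$ is unbounded. Both claims follow.
\end{proof}

\subsection{Varifolds in a slab}\label{S:slab}

We use the following case of \cite[Theorem 1.3]{ADHR}: \emph{on an $\mathcal H^{n-1}$-null set, the polar of a divergence-free matrix-valued measure on an open subset of $\R^n$ has rank at most $n-2$ almost everywhere.}

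\begin{lem}\label{L:slab}
Suppose that $\cV$ has members on which $h$ is bounded. Among them, choose $V$ whose subspace $S\subset\R^n$ of translation invariance has maximal dimension. Then \eqref{goal} holds for $V$.
\end{lem}

\begin{proof}
\emph{Step 1.} For each $s>0$ there are $K,c>0$ such that
\begin{equation}\label{nondeg}
\int_{C_K(y)}(a\cdot\nu)^4\,dV\geq c
\end{equation}
for all $y\in\spt\mu$ with $\bar\tau(y)>s$ and all unit vectors $a\in\R^n$ orthogonal to $S$.

Otherwise, translates of $V$ centred at such points $y_i$ converge to some $V'$ that is invariant along a larger subspace. By maximality, $g\equiv0$ on $V'$. If $V'$ is supported on one hyperplane, then $\bar\tau(y_i)\to0$. If it is supported on several, the inductive hypothesis gives $y_i\notin\spt\mu$ for large $i$. Both conclusions are false.

\emph{Step 2.} Suppose that \eqref{goal} fails along a sequence $R\to\infty$. From now on, constants may depend on $V$. For $s>0$, let $G$ be the set of unit lattice cubes meeting $B_R\cap\spt\mu\cap\{\bar\tau>s\}$. By Lemma \ref{L:thin}, $\#G\gtrsim\cE(4R)$ for some fixed $s$. By \eqref{nondeg} and the Caccioppoli inequality for the bounded harmonic function $h$, we have $\#G\ls\cE(2R)\ls R^{n-2}$.

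Lemma \ref{A:cubes} now provides cubes $I$ of side $\ell\to\infty$, and families $G'\subset G$ contained in $I$, with $\#G'\gtrsim\cE_I:=\int_{\pi^{-1}(3I)}g^2\,dV$. Rescale $I$ to unit size. Let $\nu'$ be the horizontal part of $\nu$. Divide the measures
\[\pi_\#\|V\|-q\,dy,\qquad\pi_\#(\nu'^{\otimes2}\|V\|),\qquad\pi_\#(\nu'^{\otimes4}\|V\|),\]
and the counting measure of $G'$, by $\cE_I$. By \eqref{Z} their total variations on $2I$ are bounded. A subsequence converges to limits $T_0,T_2,T_4$ and $\lambda\neq0$ respectively.

By Lemma \ref{A:cubes}, $F=\spt\lambda$ has dimension at most $n-3/2$. By \eqref{nondeg},
\begin{equation}\label{T4}
T_4(a,a,a,a)\geq c\lambda\qquad\text{for all unit }a\perp S.
\end{equation}

\emph{Step 3.} Apply the first and second variation formulas to a horizontal field $Y(\pi x)$ with $Y\in C_c^\infty(2I;\R^n)$, and let $B$ be its Jacobian matrix. Both $\operatorname{tr}B$ and $(\operatorname{tr}B)^2-\operatorname{tr}B^2$ have zero Lebesgue integral. So in the limit
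\begin{gather}
\int\operatorname{tr}B\,dT_0-B:dT_2=0,\label{v1}\\
\int\big((\operatorname{tr}B)^2-\operatorname{tr}B^2\big)dT_0+\big(2B^2+BB^t-2(\operatorname{tr}B)B\big):dT_2-(B\otimes B):dT_4\geq0.\label{v2}
\end{gather}

Let $\varrho=|T_0|+\operatorname{tr}T_2$. Choose a countable dense set of fields $v\in L^2(\varrho;\R^n)$ with $\operatorname{div}(v\varrho)=0$, and let $N(y)$ be the span of their values at $y$. These fields span the orthogonal complement of the gradients in $L^2(\varrho)$. Hence \eqref{v1} and \eqref{v2} extend to every $B\in L^2(\varrho)$ whose rows are orthogonal to $N$.

We have $N\supset S$, because $\varrho$ is invariant along $S$. By the theorem quoted above, $\dim N\leq n-2$ at $\varrho$-a.e.\ point of $F$. So we may take $B$ to be a measurable rank-two orthogonal projection with range in $N^\perp$ on $F$, and zero elsewhere. Then \eqref{v1} says $\int_F2\,dT_0-B:dT_2=0$, and \eqref{v2} reduces to $\int_F(B\otimes B):dT_4\leq0$. This contradicts \eqref{T4}.
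\end{proof}

\subsection{Blow-up and conclusion}

\emph{The class $\cV$ is empty.} Otherwise Lemmas \ref{L:thin} and \ref{L:slab} give $V\in\cV$ satisfying \eqref{goal}. Put $E_k=E(0,2^k)$. Then $\cR(2^k)=o(E_{k+2})$. Lemma \ref{L:mv} with $r_1\to\infty$ gives $E_k=o(\sum_{l\geq k}E_l)$, contradicting Lemma \ref{A:seq}.

Now suppose that $V_j\in\cC$ are flat with multiplicity $q$, with $\bE_j\to0$ and $\mu_j(B_2)>0$. For $y\in B_5$ let
\[\rho(y)=\sup\{r\leq1/10:E(y,r)\geq\eps\},\qquad\sup\emptyset=0.\]
Then $\sup\rho\to0$. By Lemma \ref{L:int}, $V_j$ is $(q,\eps)$-flat about $y$ at the scales between $\rho(y)$ and $1/10$. Also $\rho>0$ somewhere in $B_2$, since otherwise no ball centred there would be bad.

Lemma \ref{A:pick} gives $y_j\in B_3$ and $\theta_j\to0$ with $\rho_j=\rho(y_j)>0$ and $\rho(y)\leq2\rho_j+\theta_j|y-y_j|^2$. For $\rho_j\leq r\leq1/100$, apply Lemma \ref{L:power} with unit of length $3\rho_j+C\theta_jr^2$. At scale $r$ about $y_j$ it gives $\bm\ls(\rho_j/r+\theta_jr)^\alpha$. Hence, by Lemma \ref{L:mv},
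\[E(y_j,r)\ls(\rho_j/r)^{\alpha\beta}+o(1).\]

Since $E(y_j,\rho_j)\geq\eps$, this estimate and \eqref{split} bound the oscillation of $h$ by $Hr$ once $r/\rho_j$ exceeds a constant. So, after translation and dilation by $1/(3\rho_j)$, a subsequence converges to a member of $\cV$. This is impossible.

Therefore $\mu(B_2)=0$ when $\bE$ is small enough. Lemma \ref{L:mv}, now with $\cR=0$, gives $E(y,r)\ls\bE$ for all $y\in B_1$ and $r\leq1/10$. Lebesgue differentiation completes the proof of Proposition \ref{P:main}. \qed

\part{Compactness}

\section{Partitions into almost flat pieces}

Balls are now in $\R^{n+1}$. Fix pairwise non-parallel unit vectors $\nu_1,\dots,\nu_N$. Constants may depend on them, and $\delta$ is taken small compared with the angles between them.

Consider a partition of $M$ into pieces $P_1,\dots,P_N$. On $P_i$, the quantities $g,\tn,h$ refer to $\nu_i$ in place of $e$. Set
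\[\sigma=\sum_i\sigma_{P_i},\qquad\Gamma=\spt\sigma,\qquad X(x,r)=r^{-n}\int_{B_r(x)}g^2+r^{1-n}\sigma(B_r(x)).\]
The partition is \emph{almost minimal} if a compactly supported modification $(P_i')$ never lowers the total perimeter by more than $\sum_i|P_i\triangle P_i'|$. This property survives magnification.

\begin{Prop}\label{P:part}
For each $q$ there is $\eps>0$ with the following property. If $M$ is stable in $B_1$ with area at most $(q+\frac12)\omega_n$, and an almost minimal partition has $X(0,1)\leq\eps$, then $0\notin\Gamma$.
\end{Prop}

We first record two consequences of almost minimality.

\begin{lem}\label{L:comp}
Consider an almost minimal partition in $B_1$.
\begin{itemize}
\item[(i)] If $x\in\spt|P_i|$ and $B_r(x)\subset B_1$, then $|P_i\cap B_r(x)|\gtrsim r^n$.
\item[(ii)] Let $c_i\in Cl$ have mutual distances at least $4d>0$, and let $c=\sum c_i1_{P_i}$. Let $\psi$ be smooth, and let $v$ be the area of $\{|\psi-c|\geq d\}$. Then $\sigma(B_{1/2})\leq C(d)(v^{1/2}\|\nabla\psi\|_2+v)$.
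\end{itemize}
\end{lem}

\begin{proof}
(i) Give $P_i\cap B_r(x)$ to the piece with which it shares the most boundary. With $a(r)=|P_i\cap B_r(x)|$, this shows $\sigma_{P_i}(B_r(x))\ls a'+a$. The Michael--Simon inequality gives $a^{(n-1)/n}\ls a'+a$, which we integrate.

(ii) Take $P_i'=\{|\psi-c_i|<t\}$ for $i<N$, and let $P_N'$ be the rest. For $t\in(d,2d)$, the new boundaries and the sets $P_i\triangle P_i'$ lie in $\{|\psi-c|\geq d\}$. By the coarea formula, some $t$ gives perimeter at most $C(d)v^{1/2}\|\nabla\psi\|_2$. Joining this partition to the original one along a suitable sphere costs $\ls v$.
\end{proof}

The next lemma uses the Jacobi fields generated by translations, and it is where the transversality of the hyperplanes matters. Fix a vector $a$ with all $a\cdot\nu_i\neq0$. The vectors $c_i=(a\cdot\nu_i)\nu_i$ are then distinct. Let $c=\sum c_i1_{P_i}$.

\begin{lem}\label{L:trans}
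There are $C_0,\kappa>0$ with the following property. Let $M$ be stable in $B_{20C_0}$, with an almost minimal partition and $X=X(0,20C_0)\leq1$. Suppose that each piece is flat about $0$, with $H=1$, at all scales in $[1,C_0]$. Then there is a harmonic $\psi$ with
\[\int_{B_1}|\psi-c|^2\ls X^{n/(n-1)},\qquad\int_{B_1}|\nabla\psi|^2\ls X^{1-1/n}.\]
Moreover, $\sigma(B_{1/2})\ls X^{1+\kappa}$.
\end{lem}

\begin{proof}
Lemma \ref{L:harm} gives $\psi$ on $B_{C_0}$ satisfying the first bound there, with $\|\nabla\psi\|_{L^2(B_{C_0/2})}\ls1$. Put $\phi=\nu\psi$ and $v=a\cdot\nu$. Then $\phi+v=\nu(\psi-v\nu)$, so $\|\phi+v\|_2^2\ls X$.

Let $\eta$ be a cut-off function from $B_r$ to $B_{2r}$, with $1\le r\le C_0/40$, and let $f=\eta^2$. Test \eqref{stab} with $\eta(\phi+v)$. As $v$ is a Jacobi field,
\[0\leq Q(\phi,f\phi)+\big[Q(\phi,fv)-Q(v,f\phi)\big]+CX.\]
By Lemma \ref{L:id}, $Q(\phi,f\phi)=-\int\ip{\nabla\psi}{\nabla(f\psi)}$. The bracket equals $\int\nabla f\cdot(v\nabla\phi_0-\phi_0\nabla v)$, where
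\[\phi_0=\ip\phi1=-\sum_k\psi^k\nu^k,\qquad\psi^k=\ip\psi{e_k},\quad\nu^k=\nu\cdot e_k.\]
The field $v\nabla\nu^k-\nu^k\nabla v$ is the Lie bracket of the divergence-free tangential fields $a^T$ and $e_k^T$. Integrating it by parts, we obtain
\[\int f|\nabla\psi|^2\leq CX+\Big|\int\ip\psi{\partial_{\nabla f}\psi}\Big|+\sum_k\Big|\int v\nu^k\,\partial_{\nabla f}\psi^k\Big|+\sum_k\Big|\int\ip{\nabla f\wedge\nabla\psi^k}{a\wedge e_k}\Big|.\]

On each $P_i$, replace the undifferentiated factors $\psi$ and $v\nu^k$ by constants. The error is $\ls X^{1/2}\|\nabla\psi\|_{L^2(B_{2r})}$. By \eqref{CR}, every remaining term is a linear combination of components of the integrals
\[\int_{P_i}\ip{\nabla f\wedge\nabla\psi}{e_k\wedge e_l}=\pm\int_{P_i}df\wedge d\psi\wedge*(e_k\wedge e_l\wedge\tn).\]
Replace $\tn$ by $\nu_i$, with the same error, and apply \eqref{null}, noting that $m\ls X$. This gives
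\[\|\nabla\psi\|_{L^2(B_r)}^2\ls X+X^{1/2}\|\nabla\psi\|_{L^2(B_{20r})}.\]
After $k$ iterations, $\|\nabla\psi\|^2_{L^2(B_1)}\ls X^{1-2^{-k}}$. Choose $2^k\geq n$ and $C_0=2\cdot20^k$. Lemma \ref{L:comp}(ii) gives the last claim, with $\kappa=\frac1{2n-2}-\frac1{2n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:part}]
We argue by induction on $q$; the case $q=0$ follows from monotonicity.

\emph{Step 1: structure near $\Gamma$.} Suppose that $M_j$ satisfy the hypotheses with $X(0,1)\to0$ and $0\in\Gamma$. Each $|P_i|$ subconverges to a sum of hyperplanes normal to $\nu_i$, and the supports converge by Lemma \ref{L:comp}(i). Exactly $q$ of these hyperplanes pass through $0$: if there were fewer, the inductive hypothesis would apply in a small ball. The area bound keeps any others at a definite distance from $0$. After a fixed magnification, we may thus assume $|P_i|\to q_i|\nu_i^\perp|$, with $\sum q_i=q$.

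All area ratios centred in $B_{1/2}$, with radius at most $1/4$, are then at most $q+\frac12$. Fix a small $\eps$, and for $x\in\Gamma\cap B_{1/2}$ put
\[\rho(x)=\sup\{r\leq1/4:X(x,r)\geq\eps\}.\]
Then $\rho>0$ at $\sigma$-a.e.\ point, and $\sup\rho\to0$.

Let $r$ lie between $\rho(x)$ and a small constant. The compactness argument just given shows that each piece is, in $B_{100r}(x)$, as close as we wish to a multiple of $x+\nu_i^\perp$, provided $\eps$ is small. This holds both as varifolds and for the supports. In particular, each piece is flat at scale $r$ about $x$, with $H=1$. Let $m(x,r)$ and $\cR(x,r)$ be the rescaled quantities of Part I, summed over the pieces. We need three facts.

\smallskip
(a) \emph{For $s\leq r$, the part of $\Gamma\cap\{\rho\leq s\}$ in a ball of radius $r$ is covered by $C(r/s)^{n-1/2}$ balls of radius $s$.}

Each point of $\Gamma$ lies in the support of two pieces. So for $t\geq\rho(x)$, the set $\Gamma\cap B_{2t}(x)$ lies within $\theta t$ of finitely many $(n-1)$-planes, where $\theta$ is small and fixed. It is covered by $C\theta^{1-n}\leq\theta^{1/2-n}$ balls of radius $\theta t$. Now iterate.

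\smallskip
(b) \emph{If balls of radii $s_k$ cover all the $B_{\rho(x')}(x')$ with $x'\in\Gamma\cap B_{30r}(x)$, then $m(x,r)\ls r^{-n}\sum s_k^n$.}

Let $y\in M\setminus\Gamma$, and let $x'$ be a nearest point of $\Gamma$. If $|y-x'|\geq\rho(x')$, Theorem \ref{T1} applies to each piece in $B_{|y-x'|}(y)$ and gives $g(y)<\delta$. By (a), $\Gamma\cap\{\rho=0\}$ has zero area. So $\{g\geq\delta\}$ has area $\ls\sum s_k^n$, which accounts for the bad balls of the first kind.

Next, consider a cylinder of radius $t$ in which a piece has perimeter greater than $\delta t^{n-1}$. Let $x'\in\Gamma$ be a point of that piece in the cylinder. If $\rho(x')\leq t$, the part of the piece in the cylinder would lie in $B_{3t}(x')$, where the perimeter is at most $\eps(3t)^{n-1}$. Hence $\rho(x')>t$, and the base of the cylinder lies in the projection of $B_{2\rho(x')}(x')$. By Vitali's lemma these projections have total measure $\ls\sum s_k^n$.

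\smallskip
(c) \emph{If $\rho\leq s\leq r$ on $\Gamma\cap B_{Cr}(x)$, then $\cR(x,r)\ls(s/r)^\gamma$ for some $\gamma>0$.}

By (a) and (b), $m\ls(s/r)^{1/2}$ at scales comparable to $r$. Rescale so that $r=1$. By \eqref{fold} and Lemma \ref{L:harm}, there is a harmonic $\psi$ with $\|\psi-\tn\|_2^2\ls m$ and $\|\nabla\psi\|_2\ls1$. Lemma \ref{L:comp}(ii), with the constants $\nu_i$, gives $\sigma\ls m^{1/2}$. This proves (c).

\smallskip
\emph{Step 2: blow-up.} Choose $x_j\to0$ by Lemma \ref{A:pick}. By (c) and Lemma \ref{L:mv},
\[X(x_j,r)\ls(\rho(x_j)/r)^\gamma+o(1).\]
Rescale so that $x_j=0$ and $\rho(x_j)=1$. On any fixed ball, $\rho\leq3$ for large $j$. Pass to a subsequence so that $X_\infty(R)=\lim_jX(0,R)$ exists for dyadic $R\geq2$. Allowing constants to depend on $\eps$ from now on,
\[R^{-n}\ls X_\infty(R)\ls R^{-\gamma}.\]

Let $C_1$ be a large power of $2$. We will prove
\begin{equation}\label{charge}
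\limsup_jm(0,R)=o(X_\infty(C_1R))\qquad\text{as }R\to\infty.
\end{equation}
By Lemma \ref{L:trans}, the same bound holds for the rescaled perimeter, and hence for $\cR(0,R)$. Lemma \ref{L:mv} then gives $X_\infty(2^k)=o(\sum_{l\geq k}X_\infty(2^l))$. This contradicts Lemma \ref{A:seq}.

\smallskip
\emph{Step 3: proof of \eqref{charge}.} Write $X=X(0,C_1R)$, with $j$ large. Apply Vitali's lemma to the closed balls $\bar B_{\rho(x)}(x)$ with $x\in\Gamma\cap B_{100R}$ and $\rho(x)>0$. We get disjoint balls, with centres $z_k$ and radii $\rho_k$, such that each of the original balls meets one of at least half its radius. The definition of $\rho$ gives $\sum\rho_k^n\ls R^nX$. By (b), it suffices to show that the sum over $z_k\in B_{40R}$ is $o(R^nX)$.

Fix a large $L$. Call $k$ \emph{dominated} if, for some $l$,
\[\rho_l\geq L\rho_k\qquad\text{and}\qquad|z_k-z_l|\leq\rho_l(\rho_l/\rho_k)^{1/(4n)}.\]
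By (a), the indices dominated by $l$ with $\rho_k\in(s/2,s]$ contribute $\ls\rho_l^n(s/\rho_l)^{1/4}$. Summing over dyadic $s$ and over $l$, the dominated indices contribute $\ls L^{-1/4}R^nX$.

If $k$ is not dominated, then $\rho\leq C(L)\,t(\rho_k/t)^{1/(4n+1)}$ on $\Gamma\cap B_t(z_k)$ for $\rho_k\leq t\leq R$. By (c) and Lemma \ref{L:mv}, there is $\gamma'>0$ such that
\begin{equation}\label{dom}
X(z_k,t)\leq C(L)\big((\rho_k/t)^{\gamma'}+X\big)\qquad\text{for }\rho_k\leq t\leq R.
\end{equation}
Let $\psi$ be given by Lemma \ref{L:trans} on $B_{50R}$. We claim that there is $K=K(L)$ such that, for large $R$ and every undominated $k$,
\begin{equation}\label{low}
\int_{B_{K\rho_k}(z_k)}\big(\rho_k^2|\nabla\psi|^2+|\psi-c|^2\big)\geq\rho_k^n/K.
\end{equation}

Suppose not. Take counterexamples with $K\to\infty$ and $R/K\to\infty$, and rescale so that $z_k=0$ and $\rho_k=1$. By Lemma \ref{L:comp}(ii), $\sigma\to0$ locally. The functions $(1-|\psi-c_i|/d)_+$ show that each $|P_i|$ subconverges to some $V_i\in\cC$. By \eqref{dom}, the excess of $V_i$ tends to zero at infinity, so Proposition \ref{P:main} gives $g\equiv0$ on $V_i$. Thus $X(0,2)\to0$, contradicting $\rho_k=1$.

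Apply Vitali's lemma to the balls in \eqref{low}, and use $\rho_k\leq3$. The undominated indices contribute at most
\[C(L)\int_{B_{50R}}\big(|\nabla\psi|^2+|\psi-c|^2\big)\leq C(L)\big(R^{n-2}X^{1-1/n}+R^nX^{n/(n-1)}\big).\]
This is $o(R^nX)$, because $R^{-n}\ls X\ls R^{-\gamma}$. Letting $R\to\infty$ and then $L\to\infty$ proves \eqref{charge}.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}

To prove Theorem \ref{T2}, it suffices to find, in each $B_t$ with $t<2$, partitions $(P_i^0)$ of $M_j$ with $\sigma(B_t)+\int g^2\to0$. Indeed, minimise $\sigma(B_t)+\sum|P_i\triangle P_i^0|$ among all partitions. The minimisers are almost minimal and have the same property. By Proposition \ref{P:part}, $\Gamma$ eventually misses any given compact subset of $B_t$. Theorem \ref{T1} then applies to each piece.

\subsection{Closeness to a classical cone}

Let $\mathbf C=\sum_k|H_k|$, with repetitions allowed. Let $S$ be the common boundary and $n_k$ the unit conormals. Let $\nu_i$ be normals to the distinct hyperplanes containing the $H_k$. Choose $a\perp S$ with all $a\cdot\nu_i\neq0$. We claim that
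\[\int_{M_j}\ip{a^T}{D\chi_j}\to0\]
whenever the $\chi_j$ are supported in a fixed smaller ball and $\|\nabla\chi_j\|_2\leq1$.

By Theorem \ref{T1}, the convergence of $M_j$ is smooth away from $S$. The $s$-neighbourhood of $S$ contributes $O(s^{1/2})$ to the integral. Along a subsequence, $\chi_j$ converges weakly on each sheet to some $\chi^{(k)}$. Derivatives along $S$ integrate to zero, so the integrals converge to
\[\sum_k\int_{H_k}(a\cdot n_k)\,\partial_{n_k}\ip{\chi^{(k)}}1=\lim_j\int_{M_j}a^T\cdot\nabla\ip{\chi_j}1.\]
The last integral vanishes by minimality, which proves the claim.

Lemma \ref{L:harm} now gives harmonic $\psi_j$ with $\|\psi_j-a^T\|_2\to0$ and with $\|\nabla\psi_j\|_2$ locally bounded. The vectors $a-(a\cdot\nu_i)\nu_i$ are distinct. The level sets of $\psi_j$ around them, chosen as in the proof of Lemma \ref{L:comp}(ii), give the required partitions.

\subsection{Closeness to a union of hyperplanes}

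By the previous case and Theorem \ref{T1}, the convergence is smooth away from a finite union of subspaces of dimension at most $n-2$. Outside the $s$-neighbourhood of this union, assign each sheet to the hyperplane it approaches. Assign the neighbourhood itself to $P_1^0$. Its area is $O(s^2)$, so after adjusting $s$ by a factor of at most $2$, the total perimeter is $O(s)$. Let $s\to0$ slowly. This proves Theorem \ref{T2}. \qed

\subsection{Tangent cone analysis and conclusion}

\begin{lem}\label{L:cones}
Let $2\leq d\leq4$, and let $\Sigma_0$ be a closed connected minimal hypersurface immersed in $S^d$. If the cone over $\Sigma_0$ is stable, then $\Sigma_0$ is totally geodesic.
\end{lem}

\begin{proof}
The case $d=2$ is trivial, and the two-sided case is Simons' theorem \cite{Sim}. Ross \cite{Ross} proved that no cone over a closed non-orientable minimal surface in $S^3$ is stable.

It remains to exclude a non-orientable $\Sigma_0^3$ in $S^4$. Its Euler characteristic and third Betti number vanish, so $b_1\geq1$. Let $\omega\neq0$ be a harmonic $1$-form, viewed as a vector field. Bochner's formula reads
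\[\int|\nabla\omega|^2+2|\omega|^2-|A\omega|^2=0.\]
The components of $\phi=\nu\wedge\omega\in\Lambda^2\R^5$ change sign with $\nu$, and
\[\int|\nabla\phi|^2-|A|^2|\phi|^2=\int|\nabla\omega|^2+|\omega|^2-|A\omega|^2=-\int|\phi|^2.\]

Stability of the cone says that this quadratic form is at least $-\frac{(d-2)^2}4\int|\phi|^2=-\int|\phi|^2$. So $\phi$ is a minimiser, and $\Delta\phi+|A|^2\phi=\phi$. The component of this equation in $T\Sigma_0\wedge x$ is $2A\omega\wedge x=0$. Hence $A\omega=0$, and Bochner's formula gives $\omega=0$, a contradiction.
\end{proof}

We claim that a cone $\mathbf C$ which is a limit of stable hypersurfaces, and whose spine has dimension $n-d$ with $d\leq4$, is a sum of hyperplanes. For $d\leq1$ this follows from Theorem \ref{T2}.

Argue by induction on $d$. Tangent cones to $\mathbf C$ away from the spine are again such limits, and they have larger spines. So they are sums of hyperplanes. By Theorem \ref{T2} and a diagonal argument, the approximating hypersurfaces have locally bounded curvature away from the spine. They therefore subconverge there, as immersions, to a stable hypersurface. This limit is the product of $\R^{n-d}$ with the cone over a closed minimal hypersurface of $S^d$. Lemma \ref{L:cones}, applied to each component, proves the claim.

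In the setting of Theorem \ref{T3}, let $V$ be a subsequential varifold limit. Let $\Sigma$ be the set of points of $\spt\|V\|$ at which no tangent cone is a sum of hyperplanes. By Theorem \ref{T2}, the curvatures of $M_j$ are bounded near every other point. So $\Sigma$ is closed, and a subsequence converges smoothly outside it.

By the claim, every tangent cone at a point of $\Sigma$ has a spine of dimension at most $n-5$. The stratification theorem \cite{Alm} says that the set of such points has Hausdorff dimension at most $n-5$. This proves Theorem \ref{T3}. Corollary \ref{Cor} follows by applying the claim and Theorem \ref{T2} to the blow-down sequence. \qed

\appendix
\section{Three elementary lemmas}

\begin{lem}\label{A:seq}
A sequence with $0<E_k\leq C2^{-\gamma k}$ for large $k$, where $\gamma>0$, cannot satisfy $E_k=o(\sum_{l\geq k}E_l)$.
\end{lem}

\begin{proof}
The tails $T_k=\sum_{l\geq k}E_l$ would satisfy both $T_{k+1}/T_k\to1$ and $0<T_k\leq C'2^{-\gamma k}$.
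\end{proof}

\begin{lem}\label{A:pick}
Let $\rho\geq0$ be a bounded function on a subset of Euclidean space, with $\rho(x_0)>0$, and let $\theta=(\sup\rho)^{1/2}$. There is a point $x$ with $|x-x_0|\leq4\theta^{1/2}$ and $\rho(x)>0$ such that $\rho(x')\leq2\rho(x)+\theta|x'-x|^2$ for all $x'$.
\end{lem}

\begin{proof}
Starting from $x_0$, move to a point $x'$ violating the inequality whenever there is one. Each step at least doubles $\rho$ and has length at most $(\rho(x')/\theta)^{1/2}$. So the process stops within the stated distance.
\end{proof}

\begin{lem}\label{A:cubes}
Let $G$ be a non-empty family of at most $C_0R^{n-2}$ unit lattice cubes meeting $B_R\subset\R^n$. Let $\varrho$ be a measure with $\varrho(B_{4R})\leq C_0\#G$. For large $R$ there are a dyadic cube $I$ of side $\ell\geq R^c$ and a non-empty family $G'\subset G$ contained in $I$, such that $\#G'\geq c\varrho(3I)$ and $G'$ meets at most $(\ell/s)^{n-3/2}$ dyadic cubes of each side $s\in[1,\ell]$. Here $c=c(n,C_0)>0$.
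\end{lem}

\begin{proof}
Let $2^J$ be the largest power of $2$ below $R/n$. For $y\in G$, let $I_k(y)$ be the dyadic cube of side $2^k$ containing $y$, and put
\[a_k=\log_2\#(G\cap I_k(y))-(n-\tfrac32)k.\]
Then $a_0=0$, $a_{k+1}\geq a_k-n$, and $a_J\leq C-J/2$. So at least $(J/2-C)/n$ indices $k\leq J$ satisfy $a_k=\min_{l\leq k}a_l$.

By averaging, some $k\geq cJ$ has this property for a fixed proportion of the $y\in G$. The tripled cubes of side $2^k$ have bounded overlap. So one cube $I$ of that side contains a non-empty family $G'$ of such $y$ with $\#G'\geq c\varrho(3I)$. Each dyadic cube of side $s$ that meets $G'$ contains at least a fraction $(s/\ell)^{n-3/2}$ of $G\cap I$, which gives the last assertion.
\end{proof}

\end{document}
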